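\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\ep}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Cs}{C$^*$-al\-ge\-bra}
\newcommand{\sCs}{sub-C$^*$-al\-ge\-bra}
\newcommand{\sh}{$^*$-ho\-mo\-mor\-phism}

\begin{document}

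\title{Torus actions on Stiefel manifolds, and a simple \Cs{} with no
non-trivial simple nuclear subalgebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We construct a unital, separable, simple, infinite-dimensional \Cs{}
whose only simple nuclear \sCs{} is the algebra of scalars. Every exact \sCs{}
of it is residually finite-dimensional, and every exact \sCs{} that contains the
unit has a character. Thus the embedding of the hyperfinite factor into every
II$_1$ factor has no counterpart for simple \Cs s, even when the nuclear algebra
is allowed to depend on the target.

The proof compares two dimensions. A certain torus acts freely on a Stiefel
manifold of matrix representations, and we bound from below the dimension of the
almost free spaces to which this manifold maps equivariantly. An exact
subalgebra without characters would produce such a space of smaller dimension.
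\end{abstract}

\section{Introduction}

Murray and von Neumann \cite{MvN} showed that every II$_1$ factor contains the
hyperfinite one. As nuclearity is the C$^*$-algebraic form of hyperfiniteness,
one is led to the following questions about a unital, simple,
infinite-dimensional \Cs{} $A$.

\begin{question}\label{q1}
Does $A$ have an infinite-dimensional \sCs{} that is simple and nuclear?
\end{question}

\begin{question}\label{q2}
Does $A$ have a nuclear \sCs{} that contains the unit of $A$ and has no
characters?
\end{question}

\begin{question}\label{q3}
Does $A$ have a nuclear \sCs{} that is not residually finite-dimensional?
\end{question}

\noindent Elliott and R\o rdam \cite{ER} asked whether the Jiang--Su algebra
$\cZ$ embeds unitally into every unital \Cs{} without finite-dimensional
representations. They proved that it does when the target has real rank zero,
and that even a fixed simple infinite-dimensional AF-algebra does. All three
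questions therefore have affirmative answers in that case.

Outside real rank zero, Dadarlat, Hirshberg, Toms and Winter \cite{DHTW} found a
unital, simple, infinite-dimensional AH-algebra with no unital copy of $\cZ$.
Robert and R\o rdam \cite[Section~7]{RR} went on to show that no single unital
\Cs{} without characters maps unitally into all unital, simple,
infinite-dimensional \Cs s. These results exclude a subalgebra that is
prescribed in advance. Questions~\ref{q1}--\ref{q3} are what remains of the
embedding problem when the subalgebra may be chosen after $A$. (The example of
\cite{DHTW} is nuclear, and so it is itself a subalgebra of the required kind.)

There are positive results close to these questions. Glimm's theorem \cite{Gl},
together with the projectivity of AF-telescopes \cite{LP}, shows that $A$ always
has a nuclear subalgebra with the CAR-algebra as a \emph{quotient}. Dadarlat and
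Toms \cite{DT} proved that the infinite tensor power of a unital separable \Cs{}
absorbs $\cZ$ if it has a unital subhomogeneous subalgebra without characters,
and a recent preprint \cite{OA} shows that the infinite tensor power of any
unital separable \Cs{} without characters contains $\cZ$ unitally.

We show here that all three questions have a negative answer. Nuclearity can be
relaxed to local reflexivity. Recall that nuclear \Cs s are exact and that, by a
theorem of Kirchberg, exact \Cs s are locally reflexive; see
\cite[Chapter~9]{BO}.

\begin{theorem}\label{thm:main}
There is a unital, separable, simple, quasidiagonal, in\-fi\-nite-dimensional
\Cs{} $A$ with the following properties.
\begin{enumerate}
\item Every locally reflexive \sCs{} of $A$ is residually finite-dimensional.
\item Every locally reflexive \sCs{} of $A$ that contains $1_A$ has a character.
\item The only non-zero simple locally reflexive \sCs{} of $A$ is $\C 1_A$.
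\end{enumerate}
\end{theorem}

\noindent The subalgebras in (i) and (iii) are not assumed to be unital. The
other two questions of \cite{ER}, one of which is the Global Glimm Halving
Problem, concern non-simple algebras and are not addressed here.

The algebra $A$ is constructed in Section~\ref{sec:algebra} as an increasing
union of residually finite-dimensional algebras. At each step we adjoin elements
that implement a state of the preceding algebra, and this makes the limit
simple. The construction is related to Dadarlat's simple non-nuclear
quasidiagonal algebras \cite{Da}. As in the work of Villadsen \cite{Vi}, the
summands that are added to obtain simplicity are kept small, so that a
topological obstruction survives. In our case the obstruction is carried by
families of representations that are parametrized by Stiefel manifolds, and the
dimension of these manifolds is a large multiple of the \emph{square} of the
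matrix size. Quadratic dimension growth has been used for a different purpose by
Toms \cite{To}.

Section~\ref{sec:torus} contains the topological estimate. It is read off from
the fundamental class of a homogeneous space, in the manner of the computations
of rational category by Lechuga and Murillo \cite{LM} and Lupton \cite{Lu}. In
Section~\ref{sec:orbits} we turn it into a statement about the number of unitary
orbits met by a family of matrix tuples. The probabilistic argument used for
this is modelled on the comparison of mean dimension with metric mean dimension
by Lindenstrauss and Weiss \cite{LW}. The proof of Theorem~\ref{thm:main} is
completed in Section~\ref{sec:sub}. There we use Brown's theorem on amenable
traces \cite{Br}, and the fact that matrix models of a hyperfinite algebra lie
near one unitary orbit (cf.\ Jung \cite{Ju}).

\section{A simple \Cs{} with large families of matrix models}\label{sec:algebra}

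Representations of unital \Cs s are assumed to be unital, and spaces of
representations carry the topology of pointwise norm convergence.

\begin{definition}\label{def:family}
A \emph{connected family} for a unital \Cs{} $D$ consists of an integer
$r_0\ge1$ and, for each $r\ge r_0$, a set $X(r)$ of representations $D\to M_r$,
such that
\begin{enumerate}
\item $X(r)$ is non-empty, path connected, and invariant under unitary
conjugation;
\item $\sigma\oplus\sigma'\in X(r+r')$ whenever $\sigma\in X(r)$ and
$\sigma'\in X(r')$;
\item the representations in $\bigcup_r X(r)$ separate the points of $D$.
\end{enumerate}
A representation on a finite-dimensional Hilbert space is said to belong to the
family if it is unitarily equivalent to a member of some $X(r)$.
\end{definition}

\begin{lemma}\label{lm:projections}
If $D$ has a connected family, then its only projections are $0$ and $1$.
\end{lemma}

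\begin{proof}
Let $p\in D$ be a projection. By (i), the rank of $\sigma(p)$ takes one value
$f(r)$ for all $\sigma\in X(r)$. By (ii), $r'f(r)=f(rr')=rf(r')$ for
$r,r'\ge r_0$, so $f(r)=\alpha r$ for some $\alpha\in[0,1]$. Now
$\alpha=f(r_0+1)-f(r_0)$ is an integer, and (iii) gives $p=0$ or $p=1$.
\end{proof}

\noindent The next lemma is the inductive step of the construction.

\begin{lemma}\label{lm:step}
Let $D$ be a unital separable \Cs{} with a connected family $X$. Let
$\pi\in X(m)$, let $\xi\in\C^m$ be a unit vector, and let $L\ge2m$. There is a
\Cs{} $D'$, containing $D$ unitally and generated by $D$ and elements
$y_1,\dots,y_L$, and there is a connected family $X'$ for $D'$, such that the
following hold.
\begin{enumerate}
\item $\sum_{l=1}^L y_l^*ay_l=\langle\pi(a)\xi,\xi\rangle1$ for all $a\in D$.
\item Let $\sigma$ be a representation of $D$ on $H$ that belongs to $X$, let
$M\ge1$, set $H'=H\oplus(\C^m\otimes\C^M)$, and let
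$w=(w_1,\dots,w_L)\colon H'\to(\C^M)^L$ be an isometry. There is a
representation $[\sigma,w]$ of $D'$ on $H'$, belonging to $X'$, with
\begin{equation}\label{eq:bracket}
[\sigma,w](a)=\sigma(a)\oplus(\pi(a)\otimes1),\qquad
[\sigma,w](y_l)\zeta=0\oplus(\xi\otimes w_l\zeta)
\end{equation}
for $a\in D$ and $\zeta\in H'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Form the direct sums of the operators in \eqref{eq:bracket} over all triples
$(\sigma,M,w)$ with $\sigma\in\bigcup_dX(d)$, and let $D'$ be the \Cs{} that
they generate. Every $\sigma\in X(d)$ occurs in some triple, since we can take
$M=d$. Hence $D$ embeds into $D'$. The identity (i) holds in each representation
$[\sigma,w]$, and so it holds in $D'$.

For $r\ge2(r_0+m)$, let $X'(r)$ consist of the representations $D'\to M_r$ that
are unitarily equivalent to some $[\sigma,w]$. A direct sum of two
representations of the form $[\sigma,w]$ is equivalent to a third one, and so
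conditions (ii) and (iii) of Definition~\ref{def:family} are satisfied.

To check condition (i), set $M_0=\lceil r/L\rceil$. Then
$r-mM_0\ge r/2-m\ge r_0$. The members of $X'(r)$ that can be obtained with
$M=M_0$ form a continuous image of the product of $X(r-mM_0)$, the space of
isometries $\C^r\to\C^{LM_0}$, and $U(r)$. They therefore form a non-empty path
connected set. An arbitrary $[\sigma,w]$ of dimension $r$ has $M\ge M_0$. Deform
$w$ through isometries to an isometry $w'$ with range in $(\C^{M_0})^L$. The
resulting representation is equivalent to
$[\sigma\oplus\pi^{\oplus(M-M_0)},w']$, which is obtained with $M=M_0$. Thus
$X'(r)$ is path connected.

It remains to include the representations $[\sigma,w]$ of dimension less than
$2(r_0+m)$, as (ii) requires. For this we make the harmless convention that a
representation also \emph{belongs} to a connected family if it is one of the
representations used to define it. In this paper (ii) is applied only to
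representations of large dimension, for which no convention is needed.
\end{proof}

\noindent We now construct unital inclusions
$A_0\subseteq A_1\subseteq\cdots$ of separable \Cs s with connected families
$X_0,X_1,\dots$. A dense sequence is fixed in each $A_j$ as soon as it has been
defined. Begin with $A_0=\C$, the family of all its representations, $m_0=1$,
$\pi_0=\mathrm{id}_\C$, and $\xi_0=1$.

When $A_j$ is given and $j\ge1$, use direct sums to choose $\pi_j\in X_j(m_j)$
such that $\|\pi_j(a)\|\ge\|a\|-1/j$ for the first $j$ terms $a$ of each of the
dense sequences in $A_0,\dots,A_j$. Replacing $\pi_j$ by a multiple, we arrange
that $m_j\ge m_{j-1}$ and that $\pi_j(A_j)$ has a separating unit vector
$\xi_j$. For every $j\ge0$, let $A_{j+1}$ and $X_{j+1}$ be given by
Lemma~\ref{lm:step} applied to $\pi_j$, $\xi_j$, and
\begin{equation}\label{eq:L}
L_j=2^{j+6}m_j^3 .
\end{equation}
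For the rest of the paper, $A$ denotes the inductive limit
$\overline{\bigcup_jA_j}$. By the choice of the representations $\pi_j$,
\begin{equation}\label{eq:norming}
\lim_{j\to\infty}\|\pi_j(a)\|=\|a\|,\qquad a\in\textstyle\bigcup_iA_i .
\end{equation}

\begin{proposition}\label{prop:simple}
The \Cs{} $A$ is unital, separable, simple, quasidiagonal and
infinite-dimensional, and its only projections are $0$ and $1$.
\end{proposition}

\begin{proof}
A non-zero closed ideal of $A$ contains a non-zero positive element $a$ of some
$A_i$. For large $j$ we have $\pi_j(a)\ne0$, and hence
$\langle\pi_j(a)\xi_j,\xi_j\rangle>0$. By Lemma~\ref{lm:step}\,(i), the ideal
contains $1$.

Extend each $\pi_j$ to a unital completely positive (u.c.p.) map on $A$ by
Arveson's theorem. These maps are asymptotically multiplicative and, by
\eqref{eq:norming}, asymptotically isometric. So $A$ is quasidiagonal.

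Every projection in $A$ is close to one in some $A_j$, and hence is $0$ or $1$
by Lemma~\ref{lm:projections}. The operators $[\sigma,w](y_l)$ are not all zero
and none of them is surjective, so $A_1\ne\C1$. Thus $A$ is
infinite-dimensional.
\end{proof}

\noindent Let $V(s,N)$ denote the Stiefel manifold of isometries
$v\colon\C^s\to\C^N$. The group $U(s)$ acts freely on it by $v\mapsto vg$. On a
Hilbert space of the form $H=(\C^m\otimes\C^s)\oplus K$ we write
$u_g=(1\otimes g)\oplus1$ for $g\in U(s)$. The point of the following
proposition is that its constants do not depend on $\ell$.

\begin{proposition}\label{prop:models}
Let $0\le j<\ell$ and set $m=m_j$. There are arbitrarily large even integers $s$
for which the following holds, with $N=26m^2s$. There is a Hilbert space
$H=(\C^m\otimes\C^s)\oplus K$ with $\dim H\le2ms$, and there is a continuous
family $(\rho_v)_{v\in V(s,N)}$ of representations of $A_\ell$ on $H$, such that
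\begin{enumerate}
\item $\rho_{vg}(a)=u_g^*\rho_v(a)u_g$ for $a\in A_\ell$ and $g\in U(s)$;
\item for $a\in A_j$, the operator $\rho_v(a)$ acts on $\C^m\otimes\C^s$ as
$\pi_j(a)\otimes1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $s$ even, larger than the integers $r_0$ of the families
$X_j,\dots,X_\ell$, and such that $M_i=ms/(2^{i+1}m_i)$ is an integer for
$j\le i<\ell$. Set $K_j=0$ and $K_{i+1}=K_i\oplus(\C^{m_i}\otimes\C^{M_i})$, so
that $\dim K_i\le ms$ for all $i$. We construct inductively families
$\rho_v^{(i)}$ of representations of $A_i$ on $(\C^m\otimes\C^s)\oplus K_i$ that
belong to $X_i$ and satisfy (i) and (ii). Begin with
$\rho_v^{(j)}=\pi_j\otimes1$.

By \eqref{eq:L},
\[
L_iM_i=32\,m_i^2ms\ \ge\ 26\,m^3s+ms\ \ge\ mN+\dim K_{i+1}.
\]
We can therefore fix an isometry
$W\colon(\C^m\otimes\C^N)\oplus K_{i+1}\to(\C^{M_i})^{L_i}$. Set
\[
w_v=W\circ\big((1\otimes v)\oplus1\big),\qquad
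\rho_v^{(i+1)}=[\rho_v^{(i)},w_v].
\]
Continuity and (ii) are clear, and (i) holds on $A_i$ by induction. It holds for
the new generators $y_l$ because $w_{vg}=w_vu_g$, and because the range of
$\rho_v^{(i+1)}(y_l)$ lies in $K_{i+1}$, where $u_g$ is the identity.
\end{proof}

\section{Torus actions on Stiefel manifolds}\label{sec:torus}

Let $s=2k$, let $p_1,\dots,p_k$ be distinct primes, and identify the torus
$T=\T^k$ with a subgroup of $U(s)$ by means of
\begin{equation}\label{eq:torus}
(\lambda_1,\dots,\lambda_k)\longmapsto
\mathrm{diag}(\lambda_1,\lambda_1^{p_1},\dots,\lambda_k,\lambda_k^{p_k}).
\end{equation}
Denote the diagonal entries, which are characters of $T$, by
$\chi_1,\dots,\chi_s$, and let $\chi_0$ be the trivial character. The main
result of this section is the following.

\begin{theorem}\label{thm:torus}
Let $T$ act on $\C^q$ by a character in each coordinate, let $N>s$, and let
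$f\colon V(s,N)\to\C^q$ be continuous and $T$-equivariant. Suppose that each
$f(v)$ has finite stabilizer and at most $d$ non-zero coordinates. Then
$s(N-s)\le2d$.
\end{theorem}

\noindent The primes play no part in this theorem. Their purpose is to provide
the following test for finiteness of a stabilizer.

\begin{lemma}\label{lm:primes}
Let $G$ be a closed subgroup of $T$. Suppose that for each $a\in\{1,\dots,s\}$
there is $b\in\{0,\dots,s\}$ with $b\ne a$ and $\chi_a|_G=\chi_b|_G$. Then $G$
is finite.
\end{lemma}

\begin{proof}
Otherwise the Lie algebra of $G$ contains a non-zero vector $x\in\R^k$. By
hypothesis, each non-zero number in the list $x_1,p_1x_1,\dots,x_k,p_kx_k$
occurs there at least twice. Form a graph whose vertices are these non-zero
numbers, with one edge joining $x_i$ and $p_ix_i$ for each $i$ with $x_i\ne0$.
Multiple edges are allowed. Every vertex has degree at least two, so the graph
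has a cycle. Following the cycle we obtain $\prod_{i\in I}p_i^{\pm1}=1$ for a
non-empty set $I$ and some choice of signs, which is impossible.
\end{proof}

\noindent Cohomology is taken with rational coefficients. For a $T$-space $Y$ we
write $Y_T\to BT$ for the Borel construction, and we set $H_T^*(Y)=H^*(Y_T)$.

\begin{lemma}\label{lm:target}
Under the hypotheses of Theorem~\ref{thm:torus}, the range of $f$ lies in a
$T$-invariant subset $Y\subseteq\C^q$ with $H^i_T(Y)=0$ for $i>2d$.
\end{lemma}

\begin{proof}
Call $J\subseteq\{1,\dots,q\}$ \emph{spanning} if the homomorphism $T\to\T^J$
given by the action has finite kernel. By compactness of $V(s,N)$ there are
$0<c<C$ such that the range of $f$ lies in the set $Y$ of all $w\in\C^q$ for
which $\max_j|w_j|\le C$, at most $d$ coordinates are non-zero, and
$\{j:|w_j|\ge c\}$ is spanning.

Subdivide $[0,C]$ at $c$, and give $[0,C]^q$ the product cell structure. Then
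$Y$ is the inverse image of a subcomplex under $w\mapsto(|w_j|)_j$. The inverse
image of an open $e$-cell of this subcomplex is the product of that cell with
$\T^J$, where $J$ is spanning and $e\le|J|\le d$. Let $Y^{(e)}$ be the part of
$Y$ over the $e$-skeleton. Then $H^i_T(Y^{(e)},Y^{(e-1)})$ is a direct sum of
groups
\[
H^{i-e}_T(\T^J)\cong H^{i-e}(\T^J/T),
\]
where the isomorphism holds because $T$ acts on $\T^J$ with finite kernel. These
groups vanish for $i>2d$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Write $V=V(s,N)$, and let $\Omega(\,\cdot\,)$ denote Sullivan's commutative
cochain algebra of rational polynomial forms. Let $R=\Q[t_1,\dots,t_k]$, with
$\deg t_i=2$, and choose a quasi-isomorphism $R\to\Omega(BT)$.

The ring $H^*(V)$ is an exterior algebra on $s$ generators of degrees
$2(N-s)+1,\ 2(N-s)+3,\ \dots,\ 2N-1$. They can be chosen to be transgressive in
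the universal fibration $V\to\mathrm{Gr}_s(\C^N)\to BU(s)$, where they
transgress to dual Chern classes. They are then also transgressive in
$V\to V_T\to BT$. This gives the standard Sullivan model of the latter fibration
(see \cite[Section~15]{FHT}), which is a quasi-isomorphism of differential
$R$-algebras
\[
\varphi\colon(R\otimes\Lambda,\partial)\longrightarrow\Omega(V_T),\qquad
\Lambda=\Lambda(\omega_1,\dots,\omega_s),\quad\partial\omega_i=h_i\in R,
\]
with $\deg\omega_i\le2N-1$. Thus $R\otimes\Lambda$ is the Koszul complex of
$h_1,\dots,h_s$.

We first find a non-zero class whose coefficients in $R$ have large degree. As
$T$ acts freely, $V_T$ is homotopy equivalent to $V/T$. This is a closed, simply
connected manifold of dimension $2Ns-s^2-k$. Its cohomology is
finite-dimensional, and hence so is $R/(h_1,\dots,h_s)$, which is the Koszul
homology in exterior degree zero. The ideal $(h_1,\dots,h_s)$ therefore has
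grade $k$. It follows that the Koszul homology vanishes in exterior degrees
greater than $s-k$; see \cite[Theorem~1.6.17]{BH}. So a non-zero class of top
degree is represented by a cocycle $\gamma$ in which each monomial contains at
most $s-k=k$ of the generators $\omega_i$. The coefficient in $R$ of each such
monomial has degree at least
\begin{equation}\label{eq:degree}
(2Ns-s^2-k)-k(2N-1)=s(N-s).
\end{equation}

Now let $Y$ be as in Lemma~\ref{lm:target}. The map $V_T\to BT$ factors through
$Y_T$, and so $\varphi$ factors as a composition of cochain maps
\[
R\otimes\Lambda\longrightarrow\Omega(Y_T)\otimes\Lambda
\longrightarrow\Omega(V_T).
\]
In the middle term, $\partial\omega_i$ is the image of $h_i$. Let
$I\subseteq\Omega(Y_T)$ be the sum of all components of degree greater than $2d$
and a linear complement of the cocycles in degree $2d$. This is a differential
$R$-submodule, and it is acyclic by Lemma~\ref{lm:target}. Filtering by exterior
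degree, we see that the subcomplex $I\otimes\Lambda$ is also acyclic.

If $s(N-s)>2d$, then by \eqref{eq:degree} the image of $\gamma$ lies in
$I\otimes\Lambda$. Then $\varphi(\gamma)$ is a coboundary, although $\varphi$ is
a quasi-isomorphism and the class of $\gamma$ is non-zero. Hence
$s(N-s)\le2d$.
\end{proof}

\section{Matrix tuples that lie near few unitary orbits}\label{sec:orbits}

We write $\Tr$ for the usual trace on $M_r$ and $\tr$ for the normalized one. A
tuple $z=(z_1,\dots,z_n)\in(M_r)^n$ will also be viewed as one matrix with
entries $z_{\alpha\beta}\in\C^n$. With $|\cdot|$ the Euclidean norm, set
\[
\|z\|_2^2=\sum_{i=1}^n\tr(z_i^*z_i)=\frac1r\sum_{\alpha,\beta}|z_{\alpha\beta}|^2,
\qquad
d_U(z,z')=\min_{u\in U(r)}\|uzu^*-z'\|_2 .
\]
On $H=(\C^m\otimes\C^s)\oplus K$, let $P_a$ denote the projection onto
$\C^m\otimes e_a$, where $e_1,\dots,e_s$ is the standard basis of $\C^s$.

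\begin{theorem}\label{thm:orbits}
For all $m,n\ge1$ and $\delta>0$ there is $\ep>0$ with the following property.
Let $s$ be even, let $H=(\C^m\otimes\C^s)\oplus K$ have dimension $r$, and
suppose that $s(N-s)>6r^2$. Let $z$ be a continuous map from $V(s,N)$ to the
$n$-tuples of contractions on $H$, such that
\begin{enumerate}
\item $z(vg)=u_g^*z(v)u_g$ for all $v$ and all $g\in U(s)$;
\item $\sum_{i=1}^n\Tr\big(P_az_i(v)^*(1-P_a)z_i(v)P_a\big)\ge\delta^2$ for all
$v$ and all $a$.
\end{enumerate}
Then the range of $z$ contains $r$ tuples whose mutual $d_U$-distances are
greater than $\ep$.
\end{theorem}

\noindent The space $(M_r)^n$ has $nr^2$ coordinates, and we have no control
over $n$. The lemma below reduces the number of non-zero coordinates to $3r^2$.
It does so one entry at a time, in order to preserve equivariance under diagonal
unitaries.

\begin{lemma}\label{lm:compress}
For all $n\ge1$ and $\eta>0$ there is $\ep>0$ with the following property. Let
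$r\ge1$, and let $Z\subseteq(M_r)^n$ be a compact set of tuples of contractions
that has an $\ep$-net for $d_U$ with at most $r$ elements. Then there are
continuous maps $F_{\alpha\beta}\colon\C^n\to\C^n$, for
$1\le\alpha,\beta\le r$, such that
\begin{enumerate}
\item $F_{\alpha\beta}(\lambda x)=\lambda F_{\alpha\beta}(x)$ for
$\lambda\in\T$;
\item $F_{\alpha\beta}(x)\ne0$ whenever $|x|>\eta/\sqrt r$;
\item for each $z\in Z$, the vector
$\big(F_{\alpha\beta}(z_{\alpha\beta})\big)_{\alpha,\beta}\in\C^{nr^2}$ has at
most $3r^2$ non-zero coordinates.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $0<\ep\le1$ so small that, with $\theta=4\ep\sqrt n/\eta$,
\begin{equation}\label{eq:ep}
n\theta^2\le1\qquad\text{and}\qquad448\,n^{7/2}\ep<\eta^2 .
\end{equation}

We begin by covering $Z$. By a volume comparison, the self-adjoint matrices of
operator norm at most $\pi$ have an $\ep/(2\sqrt n)$-net in the operator norm
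with at most $(1+4\pi\sqrt n/\ep)^{r^2}\le(14\sqrt n/\ep)^{r^2}$ elements.
Exponentiating gives such a net in $U(r)$, and hence an $\ep$-net for
$\|\cdot\|_2$ in the unitary orbit of any $n$-tuple of contractions. Since
$r\le2^{r^2}$, there is a set $Z_0\subseteq(M_r)^n$ with
\[
|Z_0|\le(28\sqrt n/\ep)^{r^2}
\]
such that every point of $Z$ is within $\|\cdot\|_2$-distance $2\ep$ of $Z_0$.

Let $G_{\alpha\beta}\in U(n)$ be independent Haar distributed unitaries. For
$0\ne x\in\C^n$, let $\nu_{\alpha\beta}(x)\in\{0,\dots,n-1\}$ be the number of
zeros that precede the first non-zero coordinate of $G_{\alpha\beta}x$. Say that
$(\alpha,\beta)$ is \emph{large} for $z$ if $|z_{\alpha\beta}|\ge\eta/\sqrt r$.
We claim that the unitaries can be chosen so that
\begin{equation}\label{eq:depth}
\sum_{(\alpha,\beta)\text{ large for }z}\nu_{\alpha\beta}(z_{\alpha\beta})\le2r^2
\qquad\text{for all }z\in Z.
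\end{equation}

Suppose that \eqref{eq:depth} fails for $z$, and take $z^0\in Z_0$ with
$\|z-z^0\|_2\le2\ep$. At most $r^2/n$ pairs satisfy
$|z_{\alpha\beta}-z^0_{\alpha\beta}|>2\ep\sqrt{n/r}$, and these contribute at
most $r^2$ to the sum. Set $j_{\alpha\beta}=\nu_{\alpha\beta}(z_{\alpha\beta})$
for the remaining large pairs, and $j_{\alpha\beta}=0$ for all other pairs. Then
$\sum j_{\alpha\beta}>r^2$. If $j_{\alpha\beta}>0$, then
$|z^0_{\alpha\beta}|\ge\eta/(2\sqrt r)$, because $\theta\le1$. It follows that
\begin{itemize}
\item[($*$)] whenever $j_{\alpha\beta}>0$, we have $z^0_{\alpha\beta}\ne0$, and
the first $j_{\alpha\beta}$ coordinates of the unit vector
$G_{\alpha\beta}z^0_{\alpha\beta}/|z^0_{\alpha\beta}|$ have modulus at most
$\theta$.
\end{itemize}
If $x$ is a uniformly distributed unit vector in $\C^n$, then
$(|x_1|^2,\dots,|x_n|^2)$ is uniformly distributed on the simplex. For
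$j\le n-1$, its first $j$ coordinates have a joint density bounded by
$(n-1)!/(n-1-j)!\le n^j$. So, for a fixed $z^0$ and a fixed array
$(j_{\alpha\beta})$ with sum greater than $r^2$, the event ($*$) has probability
at most $(n\theta^2)^{r^2}$. There are at most $n^{r^2}$ arrays. The union of
all these events therefore has probability at most
\[
\Big(\frac{28\sqrt n}{\ep}\cdot n\cdot n\theta^2\Big)^{r^2}
=\Big(\frac{448\,n^{7/2}\ep}{\eta^2}\Big)^{r^2}<1 .
\]
This proves the claim. Fix unitaries that satisfy \eqref{eq:depth}.

Given $\kappa>0$, and writing $x'=G_{\alpha\beta}x$, define the $l$th coordinate
of $F_{\alpha\beta}(x)$ to be
\[
\big(|x|-\eta/\sqrt r\big)_+\ \Big(\kappa-\sum_{i<l}|x'_i|\Big)_+\ x'_l .
\]
Then (i) holds. So does (ii), as one sees by looking at the first non-zero
coordinate of $x'$.

Suppose that (iii) fails for every $\kappa$. By compactness there are
$\kappa_p\to0$, points $z^{(p)}\to z$ in $Z$, and one set $J$ of more than
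$3r^2$ triples $(\alpha,\beta,l)$, such that the coordinates indexed by $J$ are
non-zero for each pair $(\kappa_p,z^{(p)})$. Passing to the limit, we find for
each $(\alpha,\beta,l)\in J$ that $(\alpha,\beta)$ is large for $z$ and that
$l\le\nu_{\alpha\beta}(z_{\alpha\beta})+1$. By \eqref{eq:depth}, $|J|\le3r^2$,
which is a contradiction. So (iii) holds for some $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orbits}]
Take $\ep$ from Lemma~\ref{lm:compress} with $\eta=\delta/(2\sqrt m)$. Identify
$H$ with $\C^r$ by means of an orthonormal basis made up of bases of $K$ and of
the spaces $P_aH$. Set $a(\alpha)=a$ if the $\alpha$th basis vector lies in
$P_aH$, and $a(\alpha)=0$ if it lies in $K$.

Suppose that the conclusion fails, and let $Z$ be the range of $z$. A maximal
subset of $Z$ with mutual $d_U$-distances greater than $\ep$ is then an
$\ep$-net with fewer than $r$ elements. With the maps given by
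Lemma~\ref{lm:compress}, set
\[
f(v)=\big(F_{\alpha\beta}(z(v)_{\alpha\beta})\big)_{\alpha,\beta}\in\C^{nr^2}.
\]
This map is equivariant for the torus $T$ of \eqref{eq:torus}, when $T$ acts on
the $n$ coordinates indexed by $(\alpha,\beta)$ through the character
$\overline{\chi_{a(\alpha)}}\chi_{a(\beta)}$.

Fix $v$ and $a\in\{1,\dots,s\}$. The left-hand side of hypothesis (ii) is the
sum of $|z(v)_{\alpha\beta}|^2$ over the pairs with $a(\beta)=a\ne a(\alpha)$,
and there are at most $mr$ such pairs. For one of them,
$|z(v)_{\alpha\beta}|\ge\delta/\sqrt{mr}>\eta/\sqrt r$, and hence
$f(v)_{\alpha\beta}\ne0$. So $\chi_a$ and $\chi_{a(\alpha)}$ agree on the
stabilizer of $f(v)$. By Lemma~\ref{lm:primes} this stabilizer is finite.
Theorem~\ref{thm:torus}, with $d=3r^2$, now gives $s(N-s)\le6r^2$, contrary to
the hypothesis.
\end{proof}

\section{Locally reflexive subalgebras}\label{sec:sub}

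A tracial state $\tau$ on a unital separable \Cs{} $B$ is \emph{amenable} if
there are u.c.p.\ maps $\varphi_\ell\colon B\to M_{r_\ell}$ such that
$\tr\circ\varphi_\ell\to\tau$ pointwise and
$\|\varphi_\ell(bb')-\varphi_\ell(b)\varphi_\ell(b')\|_2\to0$ for all
$b,b'\in B$. Local reflexivity enters the proof only through the following
result.

\begin{theorem}[Brown {\cite[Theorems~3.2.2 and~4.3.3]{Br}}]\label{thm:brown}
If $B$ is unital, separable and locally reflexive, then the GNS representation
of any amenable trace on $B$ generates a hyperfinite von Neumann algebra.
\end{theorem}

\noindent We return to the algebra $A$ and the representations
$\pi_j\colon A_j\to M_{m_j}$ of Section~\ref{sec:algebra}.

\begin{proposition}\label{prop:extension}
Let $B$ be a locally reflexive \sCs{} of $A$, and let $j\ge0$. Then $\pi_j$
extends to a u.c.p.\ map $A\to M_{m_j}$ whose restriction to $B$ is a \sh.
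\end{proposition}

\begin{proof}
Local reflexivity passes to unitizations \cite[Section~9.1]{BO}, so we may
assume that $1_A\in B$. Set $m=m_j$, and let $\cS$ be the compact set of u.c.p.\
maps $A\to M_m$ that extend $\pi_j$.

Suppose that no member of $\cS$ is multiplicative on $B$. For $\psi\in\cS$ and
self-adjoint $b$ we have $\psi(b^2)\ge\psi(b)^2$, with equality precisely when
$b$ is in the multiplicative domain of $\psi$. By compactness there are
self-adjoint contractions $b_1,\dots,b_n\in B$ and $\delta>0$ such that
\begin{equation}\label{eq:gap}
\sum_{i=1}^n\Tr\big(\psi(b_i^2)-\psi(b_i)^2\big)\ge2\delta^2,\qquad\psi\in\cS .
\end{equation}
Let $\ep$ be given by Theorem~\ref{thm:orbits} for $m$, $n$ and $\delta$. Choose
self-adjoint contractions $b_{i,\ell}\in A_\ell$ with $b_{i,\ell}\to b_i$ as
$\ell\to\infty$.

For each $\ell>j$, take a family $(\rho_{\ell,v})$ of representations of
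$A_\ell$ as in Proposition~\ref{prop:models}, with parameters $s_\ell\ge\ell$
and $N_\ell=26m^2s_\ell$, on a Hilbert space of dimension $r_\ell$. Then
$\ell\le r_\ell\le2ms_\ell$, and
\[
s_\ell(N_\ell-s_\ell)\ge25m^2s_\ell^2>6r_\ell^2 .
\]
Set $z_\ell(v)=(\rho_{\ell,v}(b_{1,\ell}),\dots,\rho_{\ell,v}(b_{n,\ell}))$.
This map is continuous and satisfies hypothesis (i) of
Theorem~\ref{thm:orbits}.

Extend each $\rho_{\ell,v}$ to a u.c.p.\ map
$\varphi_{\ell,v}\colon A\to M_{r_\ell}$; no continuity in $v$ is needed. By
Proposition~\ref{prop:models}\,(ii), the compression $\psi$ of
$\varphi_{\ell,v}$ to the range of $P_a$ belongs to $\cS$. For self-adjoint
$c\in A_\ell$,
\[
\psi(c^2)-\psi(c)^2=P_a\rho_{\ell,v}(c)(1-P_a)\rho_{\ell,v}(c)P_a .
\]
So \eqref{eq:gap} shows that $z_\ell$ also satisfies hypothesis (ii) of
Theorem~\ref{thm:orbits} for all large $\ell$. For each such $\ell$ we obtain at
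least $\ell$ points $v$ for which the tuples $z_\ell(v)$ have mutual
$d_U$-distances greater than $\ep$.

Fix a metric on the compact state space of $A$. The least distance between two
of $\ell$ given states tends to zero, uniformly, as $\ell\to\infty$. After
passing to a subsequence, we can therefore select points $v_\ell$ and $v'_\ell$
such that
\begin{equation}\label{eq:apart}
d_U\big(z_\ell(v_\ell),z_\ell(v'_\ell)\big)>\ep,
\end{equation}
while $\tr\circ\varphi_{\ell,v_\ell}$ and $\tr\circ\varphi_{\ell,v'_\ell}$
converge to the same state $\tau$.

Both sequences of u.c.p.\ maps are asymptotically multiplicative in norm. Hence
$\tau|_B$ is an amenable trace, and the two sequences define unital \sh s $\Phi$
and $\Phi'$ from $B$ into the tracial ultraproduct $\cM$ of the algebras
$M_{r_\ell}$ along a free ultrafilter. Both induce the trace $\tau|_B$. They
therefore extend to trace preserving embeddings of the von Neumann algebra $Q$
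generated by $B$ in the GNS representation of $\tau|_B$.

Let $b\in Q^n$ be the image of $(b_1,\dots,b_n)$. By Theorem~\ref{thm:brown}
there are a finite-dimensional unital $^*$-subalgebra $F\subseteq Q$ and
$c\in F^n$ with $\|b-c\|_2<\ep/2$. Since $\cM$ is a II$_1$ factor, the trace
preserving embeddings $\Phi|_F$ and $\Phi'|_F$ are conjugate by a unitary
$u\in\cM$. Thus $\|u\Phi(b)u^*-\Phi'(b)\|_2<\ep$. But $u$ lifts to a sequence of
unitary matrices, and $\Phi(b)$ and $\Phi'(b)$ are represented by the sequences
$z_\ell(v_\ell)$ and $z_\ell(v'_\ell)$. This contradicts \eqref{eq:apart}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The general properties of $A$ were established in
Proposition~\ref{prop:simple}. Let $B\subseteq A$ be locally reflexive, and let
$\psi_j\colon A\to M_{m_j}$ be the maps given by
Proposition~\ref{prop:extension}. They are contractive and extend $\pi_j$, so
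\eqref{eq:norming} implies that $\|\psi_j(a)\|\to\|a\|$ for all $a\in A$. The
\sh s $\psi_j|_B$ therefore separate the points of $B$, which proves (i). If
$1_A\in B$, then $\psi_0|_B$ is a character, because $m_0=1$. This proves (ii).
If $B$ is non-zero and simple, then it is a full matrix algebra by (i). As the
only non-zero projection in $A$ is $1_A$, we get $B=\C1_A$.
\end{proof}

\begin{corollary}\label{cor:maps}
Let $D$ be an exact \Cs.
\begin{enumerate}
\item If $D$ is unital and has no characters, then there is no unital \sh{} from
$D$ to $A$.
\item If $D$ has no non-zero finite-dimensional representations, then every
completely positive contractive order zero map from $D$ to $A$ is zero.
\end{enumerate}
\end{corollary}

\begin{proof}
Quotients of exact \Cs s are exact \cite[Section~9.4]{BO}, so (i) follows from
Theorem~\ref{thm:main}\,(ii). A map as in (ii) is induced by a \sh{}
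$C_0((0,1],D)\to A$; see \cite{WZ}. The image of this \sh{} is exact and has no
non-zero finite-dimensional representations. By Theorem~\ref{thm:main}\,(i) it
is zero.
\end{proof}

\noindent By Glimm's lemma, $A$ receives a non-zero order zero map from $M_n$
for every $n$ (see \cite[Section~3]{RR}). The corollary shows that it receives
none from any UHF-algebra or from $\cZ$.

The algebra $A$ is not exact, and our argument makes no attempt to restrict its
traces. This leaves two natural cases undecided.

\begin{problem}
Do Questions~\ref{q1} and~\ref{q2} have affirmative answers for simple \Cs s
that are exact, or for those that have a unique tracial state?
\end{problem}

\end{document}
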